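\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newcommand{\GCP}{\mathrm{GCP}}

\begin{document}

\title{Optimal Separations of Regular and Tree-like Resolution\\ from General Resolution}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every resolution refutation of size $S$ can be converted into a tree-like, regular refutation of size $2^{O(S/\log S)}$. This removes a factor $\log\log S$ from the exponent in the simulation of Ben-Sasson, Impagliazzo, and Wigderson, and matches their lower bound. We also prove that the same bound is optimal for dag-like regular resolution: there are guarded, xor-ified pebbling formulas of constant width which have pool resolution refutations of size $O(S)$, but require regular refutations of size $2^{\Omega(S/\log S)}$. The worst-case cost of either restriction is therefore $2^{\Theta(S/\log S)}$.
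\end{abstract}

\section{Introduction}

A backtracking search that fails to satisfy a CNF formula leaves behind a tree-like resolution refutation. Clause learning lets the search reuse what it has derived, and together with restarts it gives the full strength of general resolution~\cite{PD}. Regular resolution lies between these extremes: clauses may be reused, but no variable may be resolved on twice along a path. Both tree-like and regular refutations can be exponentially larger than general ones. A basic question is exactly how much larger they can be, as a function of the size $S$ of a general refutation.

For tree-like resolution, Ben-Sasson, Impagliazzo, and Wigderson~\cite{BIW} came within a doubly logarithmic factor of the right exponent. They gave pebbling formulas which require tree-like size $2^{\Omega(S/\log S)}$, and they proved that tree-like size
\[
2^{O(S\log\log S/\log S)}
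\]
always suffices. Their upper bound has also been the best one available for regular resolution.

For regular resolution the gap has been wider. Goerdt~\cite{Goerdt} proved a superpolynomial separation from general resolution, and Alekhnovich, Johannsen, Pitassi, and Urquhart~\cite{AJPU} proved an exponential one. Urquhart~\cite{Urq} used guarded, xor-ified pebbling formulas to obtain the lower bound $2^{\Omega(S/(\log^7 S\,\log\log S))}$. Vinyals, Elffers, Johannsen, and Nordstr\"om~\cite{VEJN} lowered the exponent of the logarithm from $7$ to $3$, up to a power of $\log\log S$. We know of no later improvement to either the upper or the lower bounds.

The present paper closes both gaps. We show that tree-like size $2^{O(S/\log S)}$ always suffices, and that regular size $2^{\Omega(S/\log S)}$ is sometimes necessary. The formulas for the lower bound have linear size refutations even in pool resolution, the system introduced by Van Gelder~\cite{VG} to model clause learning without restarts. So the separation of regular resolution from pool resolution is optimal as well.

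Bonet, Buss, and Johannsen~\cite{BBJ} found polynomial size pool refutations for formulas that are hard for regular resolution. They lay out a refutation as a depth-first tree with lemmas, and control each clause through the literals on its branch. They complete an unfinished leaf by a dichotomy: either it can be finished directly, or a detour is taken, and the detour uses up part of a bounded supply. They use this method to introduce lemmas. We use the same depth-first layout to remove them.

The paper is organized as follows. Section~\ref{sec:prelim} defines the proof systems and states the theorems. Section~\ref{sec:tree} gives the simulation, which has two ingredients. The first is a halving recursion of the kind used for pebbling and circuit depth by Hopcroft, Paul, and Valiant~\cite{HPV}, Paterson and Valiant~\cite{PV}, and Dymond and Tompa~\cite{DT}, and for resolution in~\cite{BIW}. If this recursion tests the lemmas one at a time, each lemma of width $w$ costs a factor $w+1$ in size. The second ingredient avoids this cost. Along a depth-first traversal the branch changes by one variable per step, so $w$ consecutive steps involve only $O(w)$ variables altogether. This allows the recursion to count shared variables instead of lemmas.

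Section~\ref{sec:formulas} defines the hard formulas and gives their pool refutations. Section~\ref{sec:lower} proves the lower bound for regular resolution. Guards are taken from~\cite{AJPU,Urq}, and xor-ification is due to Alekhnovich and Razborov, see~\cite{BS}. The underlying graphs are the local expanders of Erd\H os, Graham, and Szemer\'edi~\cite{EGS}, with each vertex expanded into a chain, much as in the work of Alwen, Blocki, and Pietrzak~\cite{ABP}. The new point is to assign guards to whole chains. The adversary survives queries to a constant fraction of the chains while keeping a constant fraction of them within reach, and therefore a constant number of guards per clause is enough.

\section{Preliminaries and main theorems}\label{sec:prelim}

Logarithms are base two, and $[p]=\{0,\ldots,p-1\}$. A \emph{clause} is a set of literals on distinct variables, and a CNF formula is a set of clauses. The \emph{resolution rule} infers $A\lor B$ from the \emph{premises} $A\lor x$ and $B\lor\overline x$; here $x$ is the \emph{resolution variable}.

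\begin{definition}
A \emph{refutation} of $F$ is a directed acyclic graph labeled with clauses. Each clause is either an \emph{initial clause} from $F$ or is inferred from two premises, and each clause lies on a path to the root, which is the empty clause $\Box$. The \emph{size} is the number of nodes, and the \emph{width} is the largest number of literals in a clause. The refutation is \emph{tree-like} if the graph is a tree. It is \emph{regular} if no path has two inferences with the same resolution variable.
\end{definition}

We speak of a node and its clause interchangeably. Every variable of a refutation is resolved on somewhere, so a refutation of size $S$ has at most $S$ variables.

\begin{definition}
A \emph{pool refutation} of $F$ is an ordered binary tree of resolution inferences with root $\Box$, in which no branch resolves twice on the same variable. Each leaf is either a clause of $F$ or a \emph{lemma}, that is, a clause which occurs earlier in the postorder of the tree.
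\end{definition}

This is the version of pool resolution used in~\cite{BBJ}, called regRTL in~\cite{BHJ}. Identifying each lemma with its earlier occurrence gives an ordinary refutation which is no larger.

A \emph{decision tree for $F$} queries variables until the answers falsify a clause of $F$. A variable whose value is already known is never queried again. We use two standard facts. First, a decision tree for $F$ with $L$ leaves yields a tree-like, regular refutation of size less than $2L$. Second, if $P$ refutes $F$ and $\rho$ is a partial assignment, then the restricted formula $F{\upharpoonright}\rho$ has a refutation no larger than $P$, in which each clause is contained in $C{\upharpoonright}\rho$ for some clause $C$ of $P$ not satisfied by $\rho$.

Our main upper bound is:

\begin{theorem}\label{thm:tree}
If $F$ has a resolution refutation of size $S\ge2$, then $F$ has a tree-like, regular refutation of size $2^{O(S/\log S)}$.
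\end{theorem}

It is derived from a bound on depth.

\begin{theorem}\label{thm:depth}
Let $1\le w\le S$. If $F$ has a refutation of size at most $S$ and width at most $w$, then $F$ has a decision tree of depth at most
\[
\frac{144\,S}{12+\log(S/w)}.
\]
\end{theorem}

For constant $w$, depth $O(S/\log S)$ already follows from~\cite{DT}. Theorem~\ref{thm:depth} gives this depth for all $w\le S^{1-\epsilon}$, for any fixed $\epsilon>0$. The matching lower bound uses the guarded chain pebbling formulas $\GCP_p$, defined in Section~\ref{sec:formulas} for all sufficiently large powers of two $p$.

\begin{theorem}\label{thm:sep}
The formulas $\GCP_p$ have constant width and $O(p\log p)$ clauses. Furthermore:
\begin{itemize}
\item[\rm(a)] $\GCP_p$ has a pool refutation of size $O(p\log p)$.
\item[\rm(b)] Every regular refutation of $\GCP_p$ has size at least $2^{p/128}$.
\end{itemize}
\end{theorem}

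Given $S$, take the largest $p$ for which the refutation in (a) has size at most $S$. Then $p=\Omega(S/\log S)$. Since a tree-like refutation can be made regular without increasing its size, we obtain:

\begin{corollary}
Among the formulas with resolution refutations of size at most $S$, the maximum of the least size of a regular refutation is $2^{\Theta(S/\log S)}$. The same holds with ``tree-like'' in place of ``regular''. Both statements remain true for formulas with pool refutations of size at most $S$.
\end{corollary}

\section{Tree-like refutations from depth-first traversals}\label{sec:tree}

Fix a refutation $P$ of $F$ of size at most $S$ and width at most $w$, where $1\le w\le S$. Traverse $P$ depth-first, starting at $\Box$. A \emph{step} does one of two things. If the current clause has an unvisited premise, the step moves to such a premise. Otherwise it \emph{finishes} the current clause and returns to the clause from which it was first reached. The last step finishes $\Box$, and there are at most $2S$ steps.

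The traversal moves in a spanning tree of $P$. A premise that was visited earlier plays the role of a lemma. It cannot lie on the current branch, since $P$ is acyclic, so it is already finished. Thus every premise is finished before the clause inferred from it.

\begin{definition}
Let $h$ be least such that $2^hw\ge2S$; note that $2^hw<4S$. Cut the sequence of steps into $2^h$ consecutive segments of at most $w$ steps each, some of which may be empty. The \emph{block} $B_i$ is the set of clauses finished during the $i$-th segment. The set $V_i$ consists of the variables that occur in a clause of $B_i$ or in a premise of such a clause.
\end{definition}

A block can contain $w$ clauses of width $w$. The next lemma shows that they nevertheless have few variables.

\begin{lemma}\label{lem:block}
For every $i$, $|B_i|\le w$ and $|V_i|\le2w$.
\end{lemma}

\begin{proof}
Assume the $i$-th segment is nonempty. Let $T$ be the set of clauses which are current at the start of one of its steps. Then $B_i\subseteq T$ and $|T|\le w$. Also $T$ is connected in the spanning tree, so it has a clause $A$ nearest the root, and every clause of $T$ is reached from $A$ by passing to premises within $T$.

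Passing from a clause to a premise introduces no variable except the resolution variable. Hence every variable of $V_i$ either occurs in $A$ or is the resolution variable used to infer a member of $T$. There are at most $w$ variables of each kind.
\end{proof}

\begin{definition}
Let $I$ be an interval of block indices, and put $V(I)=\bigcup_{i\in I}V_i$. A clause is \emph{in $I$} if it belongs to $B_i$ for some $i\in I$. An \emph{import} of $I$ is a premise of a clause in $I$ which belongs to a block before $I$. The \emph{weight} of $I$ is
\[
m(I)~=~w|I|+\sum_{i\in I}|V_i|-|V(I)|.
\]
\end{definition}

By Lemma~\ref{lem:block},
\begin{equation}\label{eq:range}
w|I|\le m(I)\le3w|I|.
\end{equation}
If $I$ is split into intervals $I_1$ and $I_2$, and $X=V(I_1)\cap V(I_2)$, then
\begin{equation}\label{eq:split}
m(I)=m(I_1)+m(I_2)+|X|.
\end{equation}

\begin{lemma}\label{lem:rec}
Let $I$ be an interval of $2^j$ block indices, and let $\rho$ be a partial assignment that falsifies a clause in $I$. There is a tree of queries of depth at most
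\[
\frac{12\,m(I)}{j+12}
\]
such that, at each leaf, $\rho$ and the answers together falsify either a clause of $F$ or an import of $I$.
\end{lemma}

\begin{proof}
We use induction on $j$. If $j=0$, then $I$ is a single block and $m(I)=w$. As long as the falsified clause is in this block and is not initial, query its resolution variable and pass to the premise which is now falsified. Each such move leads to a clause that was finished earlier. So after at most $w$ queries we reach an initial clause or an import.

Let $j\ge1$, and split $I$ into its earlier half $I_1$ and its later half $I_2$. Write $m=m(I)$ and $X=V(I_1)\cap V(I_2)$. An import of $I_1$ is an import of $I$. An import of $I_2$ is either an import of $I$ or a clause in $I_1$; in the latter case we call it a \emph{crossing lemma}. All the variables of a crossing lemma belong to $X$. There are two cases.

\begin{description}
\item[(i)] Suppose $|X|<m/(j+12)$. Query all the variables of $X$. This determines the truth value of every crossing lemma. At a leaf where some clause in $I_1$ is falsified, attach the tree for $I_1$ given by the induction hypothesis. At any other leaf, the clause falsified by $\rho$ is in $I_2$, and every crossing lemma is true. There we attach the tree for $I_2$, which then cannot end at a crossing lemma.

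By (\ref{eq:range}), each half has weight at least $w|I|/2\ge m/6$. By (\ref{eq:split}), each half therefore has weight at most $5m/6$. The depth is at most
\[
\frac{m}{j+12}+\frac{10\,m}{j+11}~\le~\frac{12\,m}{j+12},
\]
since $10(j+12)\le11(j+11)$.

\item[(ii)] Suppose $|X|\ge m/(j+12)$. If $\rho$ falsifies a clause in $I_1$, use the tree for $I_1$. Otherwise use the tree for $I_2$, without first testing the crossing lemmas. A leaf of this tree that ends at a crossing lemma is unfinished. It falsifies a clause in $I_1$, so we finish it by attaching the tree for $I_1$.

Both halves may now be traversed on one branch, but the shared variables have dropped out of the weight. By (\ref{eq:split}), the depth is at most
\[
\frac{12\,(m-|X|)}{j+11}~\le~\frac{12\,m}{j+11}\Bigl(1-\frac1{j+12}\Bigr)~=~\frac{12\,m}{j+12}.
\]
\end{description}
In both cases every leaf falsifies a clause of $F$ or an import of $I$.
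\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:depth}]
Apply Lemma~\ref{lem:rec} to the interval $I$ of all $2^h$ blocks and the empty assignment, which falsifies $\Box$. This interval has no imports, so the result is a decision tree for $F$. The bound follows from $m(I)\le3w2^h<12S$ and $h\ge\log(S/w)$.
\end{proof}

It remains to dispose of wide clauses. We do this by the greedy method of Clegg, Edmonds, and Impagliazzo~\cite{CEI}, see also~\cite{BW}.

\begin{proof}[Proof of Theorem~\ref{thm:tree}]
Let $P$ be a refutation of size $S$, and put $w=\lceil\sqrt S\rceil$. Call a clause of $P$ \emph{wide} under a partial assignment if it is not satisfied and has more than $w$ unassigned literals. There are at most $2S$ literals. So, if there are wide clauses, some unassigned literal occurs in at least a fraction $w/(2S)$ of them. Query this literal, and repeat on each branch until no wide clause remains.

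No answer creates a wide clause, and the answer ``true'' removes at least a fraction $w/(2S)$ of them. Hence each branch has at most $q=\lfloor(2S/w)\ln S\rfloor+1$ answers ``true''. A branch has length at most $S$ and is determined by the positions of these answers. The number of leaves is therefore at most
\[
(S+1)^q=2^{O(\sqrt S\log^2S)}.
\]

At a leaf with assignment $\rho$, the formula $F{\upharpoonright}\rho$ has a refutation of size at most $S$ and width at most $w$. By Theorem~\ref{thm:depth} it has a decision tree of depth $O(S/\log S)$. Attaching these trees gives a decision tree for $F$ with $2^{O(S/\log S)}$ leaves.
\end{proof}

\section{Guarded chain pebbling formulas}\label{sec:formulas}

The formulas are built from two graphs, one for the pebbling structure and one for the guards. Both come from the following standard construction. A bipartite graph with $n$ vertices on each side is a \emph{$\delta$-disperser} if any two sets on opposite sides, each of size at least $\delta n$, are joined by an edge.

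\begin{lemma}\label{lem:disp}
For each $0<\delta<1$ there is a $d$ such that $\delta$-dispersers of maximum degree at most $d$ exist for every $n\ge 1$.
\end{lemma}

\begin{proof}
Take the union of $d=\lceil2/\delta^2\rceil$ independent random perfect matchings. Two given sets of size at least $\delta n$ have no edge between them with probability at most $(1-\delta)^{\delta nd}\le e^{-2n}$. There are only $4^n$ pairs of sets.
\end{proof}

From now on $p$ is a sufficiently large power of two. The next lemma is essentially from~\cite{EGS}.

\begin{lemma}\label{lem:graph}
There is a directed graph $G$ on $[p]$, with $u<v$ for every edge $(u,v)$, and an integer $\Delta=O(\log p)$ with $\Delta>\log p$, such that:
\begin{itemize}
\item[\rm a.] Every vertex has at most $\Delta$ predecessors.
\item[\rm b.] The vertex $v-2^i$ is a predecessor of $v$ whenever $1\le 2^i\le v$.
\item[\rm c.] Let $a$ be an integer and $1\le r\le p$. If $U\subseteq[a-r,a)$ and $U'\subseteq[a,a+r)$ are sets of at least $r/8$ vertices each, then there is an edge from $U$ to $U'$.
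\end{itemize}
\end{lemma}

\begin{proof}
Let $d_0$ be the degree given by Lemma~\ref{lem:disp} for $\delta=1/24$. For each power of two $\ell\le p$, cut $[p]$ into consecutive cells of length $\ell$. Place a $(1/24)$-disperser from each cell to itself and to each of the next four cells, and keep only its edges $(u,v)$ with $u<v$. Add the edges required by b. Then a.\ holds with $\Delta=(5d_0+1)(\log p+1)$.

For c., choose $\ell$ with $\ell\le r<2\ell$. The set $U$ meets at most three cells of length $\ell$, so it has at least $\ell/24$ vertices in one of them. The same is true of $U'$. The indices of these two cells differ by at most four, since $2r<4\ell$. The disperser between them has an edge from $U$ to $U'$. This edge was kept, because every member of $U$ is less than every member of $U'$.
\end{proof}

\begin{definition}
The \emph{route} to a vertex $t$ starts at $p-1$. From a vertex $v>t$ it passes to the least predecessor of $v$ which is at least $t$, and it stops at $t$.
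\end{definition}

By condition b., each step of the route more than halves the difference $v-t$. So a route has at most $\log p+1$ vertices.

\begin{lemma}\label{lem:guards}
There are a constant $d_1$ and a relation ``$g$ guards $t$'' on $[p]$ such that:
\begin{itemize}
\item[\rm a.] Every vertex is guarded by at most $d_1$ vertices.
\item[\rm b.] If $g$ guards $t$, then $g$ is neither on the route to $t$ nor a predecessor of $t$. In particular $g\ne t$.
\item[\rm c.] If $W,R\subseteq[p]$ both have size at least $p/128$, then some $g\in W$ guards some $t\in R$.
\end{itemize}
\end{lemma}

\begin{proof}
Take a $(1/256)$-disperser on $[p]\times[p]$ of degree at most $d_1$. Add one uniformly random shift, modulo $p$, to the first coordinate of all its edges. For each $t$, condition b.\ forbids at most $2\Delta$ values of $g$. Hence the expected number of forbidden edges is at most $d_1p\cdot2\Delta/p=2d_1\Delta$, which is at most $p/256$ for large $p$. Fix a shift with at most this many forbidden edges, and delete them.

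Conditions a.\ and b.\ now hold. For c., at least $p/256$ members of $W$ have lost no edge, and one of them has an edge to $R$.
\end{proof}

Each vertex of $G$ will carry a chain of $\Delta$ implications, which collects its predecessors one at a time.

\begin{definition}
The formula $\GCP_p$ has variables $x_{v,j,0}$ and $x_{v,j,1}$, for $v\in[p]$ and $1\le j\le\Delta$. These are the variables \emph{of the vertex $v$}. We use the abbreviations
\[
y_{v,j}=x_{v,j,0}\oplus x_{v,j,1}\qquad\text{and}\qquad z_v=y_{v,\Delta}.
\]
Let $u_1<\cdots<u_k$ be the predecessors of $v$. The \emph{link} $L_{v,j}$ is the implication
\[
y_{v,j-1}\land z_{u_j}\rightarrow y_{v,j},
\]
where the hypothesis $y_{v,j-1}$ is omitted if $j=1$, and the hypothesis $z_{u_j}$ is omitted if $j>k$. The \emph{guards} of $L_{v,j}$ are the variables $x_{g,j,0}$ and $x_{g,j,1}$ for all $g$ that guard $v$. The clauses of $\GCP_p$ are:
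\begin{itemize}
\item[($\alpha$)] For each link, and each assignment to its variables and its guards which violates the link, the clause on all of these variables that is falsified by the assignment.
\item[($\beta$)] The two clauses on $x_{p-1,\Delta,0}$ and $x_{p-1,\Delta,1}$ that express $z_{p-1}=0$.
\end{itemize}
\end{definition}

The clauses of a link are together equivalent to the link, and each of them contains every guard of the link. The width is at most $6+2d_1$, and there are $O(p\Delta)=O(p\log p)$ clauses. We have made no attempt to keep the constants small.

\begin{proof}[Proof of Theorem~\ref{thm:sep}(a)]
The two \emph{fact clauses} of $y_{v,j}$ are $x_{v,j,0}\lor x_{v,j,1}$ and $\overline x_{v,j,0}\lor\overline x_{v,j,1}$. Together they say that $y_{v,j}=1$.

We first describe a constant size derivation $Q_E$ for each fact clause $E$ of $y_{v,j}$. Start with the assignment that falsifies $E$. Consider the hypotheses of $L_{v,j}$ which are present, first $y_{v,j-1}$ and then $z_{u_j}$. For each one, query its two variables. If they give the hypothesis the value $0$, stop at the fact clause just falsified, and make this leaf the left child of its parent. If all hypotheses have value $1$, query the guards and stop at the falsified clause of type~($\alpha$). Label each inner node with $E$ together with the negations of the answers so far. Every inner node is then the resolvent of its children. So $Q_E$ derives $E$ from initial clauses and from the fact clauses of the hypotheses, and each of these fact clauses occurs as a leaf.

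The refutation is built from left to right, as in~\cite{BBJ}. Begin with the derivation of $\Box$ from the two clauses~($\beta$) and the two fact clauses of $z_{p-1}$. Leaves labeled with fact clauses are initially unfinished. Repeatedly take the leftmost unfinished leaf, with clause $E$. If $E$ has been expanded before, the leaf becomes a lemma. Otherwise \emph{expand} $E$, by replacing the leaf with $Q_E$.

Order the $y_{v,j}$ lexicographically by $(v,j)$. The hypotheses of a link precede its conclusion, so $E$ does not recur as a leaf inside its own expansion. Thus every lemma occurs earlier in postorder. Each fact clause is expanded at most once, so the size is $O(p\Delta)$.

It remains to check that no branch resolves twice on a variable. Apart from guards, a branch queries the pairs of variables of a strictly decreasing sequence of $y_{v,j}$'s. Guards are queried only in the last derivation $Q_E$ that the branch enters. Suppose this $E$ is a fact clause of the vertex $t$. We claim that the vertices whose expansions the branch passes through are those of the route to $t$.

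The branch leaves a vertex $v$ only through a leaf for a hypothesis $z_{u_j}$ of some link $L_{v,j}$, and then $t\le u_j$. We must show that $t>u_{j-1}$ if $j>1$. Say that $y_{v,j}$ \emph{depends on} the hypotheses of $L_{v,j}$, and on everything they depend on. By induction, once the subtree at a fact clause of some $y$ is complete, both fact clauses of everything on which $y$ depends have been expanded. Now a fact clause of $y_{v,j-1}$ lies to the left of our leaf for $z_{u_j}$. Moreover $y_{v,j-1}$ depends on $z_{u_{j-1}}$, and hence, through the edges $(u-1,u)$, on every $y_{u,i}$ with $u\le u_{j-1}$. All fact clauses of these vertices have therefore been expanded already, so $t>u_{j-1}$. This proves the claim.

By the claim, each variable resolved on before the guards belongs to a vertex on the route to $t$, or to a predecessor of $t$. By Lemma~\ref{lem:guards}b., none of these variables is a guard of a link of $t$. So the tree is a pool refutation.
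\end{proof}

\section{The lower bound for regular resolution}\label{sec:lower}

We shall walk through a regular refutation from the root, answering its queries at random. A variable that has been queried and then dropped from the current clause can never be used again, and so it disables the links that it guards. We show that the refutation must therefore retain many of the random answers.

A \emph{descending path} is a sequence of vertices of $G$ in which each vertex after the first is a predecessor of the one before it. For $Q\subseteq[p]$, a vertex is \emph{$Q$-reachable} from $v$ if there is a descending path from $v$ to it which contains no member of $Q$.

\begin{definition}
A vertex $v$ is \emph{$Q$-clear} if $|Q\cap(v-r,v]|\le r/8$ for all $1\le r\le v+1$.
\end{definition}

A $Q$-clear vertex is not in $Q$, and a vertex that is not $Q$-clear stays so when $Q$ grows. The next lemma is a one-sided form of the argument about good vertices in~\cite{EGS}.

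\begin{lemma}\label{lem:clear}
Let $Q\subseteq[p]$.
\begin{itemize}
\item[\rm(i)] At most $8|Q|$ vertices are not $Q$-clear.
\item[\rm(ii)] If $v$ is $Q$-clear and $1\le r\le v+1$, then at least $r/2$ of the vertices in $(v-r,v]$ are $Q$-reachable from $v$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), take the largest vertex that is not $Q$-clear, together with an interval witnessing this. Repeat with the vertices below that interval. The resulting intervals are disjoint and cover all vertices that are not $Q$-clear. In each of them $Q$ has density greater than $1/8$.

For (ii), let $N(r)$ count the vertices in $(v-r,v]$ which are neither in $Q$ nor $Q$-reachable from $v$. We prove $N(r)\le(r-1)/4$ by induction. Clearly $N(1)=0$. Let $r\ge2$ and $s=\lceil r/2\rceil$, so that $s<r$ and $3s\le2r$. The interval $(v-s,v]$ contains at least $s-s/8-N(s)\ge s/8$ reachable vertices. By Lemma~\ref{lem:graph}c., fewer than $s/8$ vertices of $(v-r,v-s]$ fail to be a predecessor of one of these. Each of the other vertices of $(v-r,v-s]$ is reachable or is in $Q$. Hence
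\[
N(r)\le\frac{s-1}4+\frac s8=\frac{3s-2}8\le\frac{r-1}4.
\]
So $(v-r,v]$ contains at least $r-r/8-r/4\ge r/2$ reachable vertices.
\end{proof}

\begin{definition}
Let $\sigma$ be a descending path from $p-1$ with last vertex $t$. The \emph{$\sigma$-values} of the $y_{v,i}$ with $v\ne t$ are as follows. If $v$ is not on $\sigma$, then $y_{v,i}=1$ for all $i$. If $\sigma$ passes from $v$ to its $k$-th predecessor, then $y_{v,i}=1$ exactly for $i<k$.
\end{definition}

\begin{lemma}\label{lem:path}
Let $\sigma$ be as above and $1\le j\le\Delta$. Extend the $\sigma$-values by letting $y_{t,i}=1$ exactly for $i<j$. Any assignment that produces these values satisfies all clauses of $\GCP_p$ except clauses of the link $L_{t,j}$.
\end{lemma}

\begin{proof}
We have $z_v=0$ for each $v$ on $\sigma$, so the clauses~($\beta$) hold. Suppose the conclusion $y_{v,i}$ of a link is $0$. Then $v$ is on $\sigma$. If $i$ is not the least index with $y_{v,i}=0$, then the hypothesis $y_{v,i-1}$ is $0$. If $i$ is the least such index and $v\ne t$, then the $i$-th predecessor $u_i$ is on $\sigma$, and the hypothesis $z_{u_i}$ is $0$. The only remaining link is $L_{t,j}$.
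\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sep}(b)]
Let $P$ be a regular refutation of $\GCP_p$, and put $q=p/64$. We define a random walk that starts at $\Box$. At each inference it gives a value to the resolution variable and moves to the premise falsified by the answers so far. By regularity, no variable is queried twice.

The walk maintains the set $Q$ of vertices of which some variable has been queried, and a descending path $\sigma$ from $p-1$ with last vertex $v$. The following conditions will hold throughout.
\begin{itemize}
\item[a.] The vertex $v$ is $Q$-clear.
\item[b.] At least half of the vertices in $(v,p-1]$ are not $Q$-clear.
\item[c.] If both variables of some $y_{u,i}$ have been queried, their answers give it its $\sigma$-value.
\end{itemize}
Initially $Q$ is empty and $\sigma$ consists of $p-1$ alone. While $|Q|\le q$, condition b.\ and Lemma~\ref{lem:clear}(i) give $p-1-v\le16q=p/4$. By Lemma~\ref{lem:clear}(ii), applied with $r=v+1$,
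\begin{equation}\label{eq:reach}
\text{at least $3p/8$ vertices are $Q$-reachable from $v$.}
\end{equation}

Suppose $|Q|<q$ and a variable of the vertex $u$ is queried. If $u\notin Q$, we call this variable the \emph{key} of $u$, and we first update $Q$ and $\sigma$. Let $Q'=Q\cup\{u\}$. At most $8q=p/8$ vertices are not $Q'$-clear. So by (\ref{eq:reach}) there is a largest vertex $v'$ which is $Q'$-clear and $Q$-reachable from $v$. Extend $\sigma$ to $v'$ along a path that avoids $Q$, and replace $Q$ by $Q'$.

Condition a.\ is preserved by the choice of $v'$. If $v'<v$, then by Lemma~\ref{lem:clear}(ii) at least half of the vertices in $(v',v]$ are reachable from $v$ avoiding the old set $Q$. By maximality none of these is $Q'$-clear, so b.\ is preserved. The extension avoids the old set $Q$, so the $\sigma$-values at its vertices are unchanged, and c.\ is preserved.

Now $u\in Q$, so $u$ is not the last vertex of $\sigma$, and its $\sigma$-values are defined. If the queried variable is the first of its pair to be queried, answer with a fresh, uniformly random bit. Otherwise answer as required by c. In particular, every key receives a random answer. The walk stops as soon as it has answered the $q$-th key and moved to the corresponding premise.

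The walk never reaches an initial clause. Indeed, by c.\ and since $v\notin Q$, the answers extend to an assignment as in Lemma~\ref{lem:path}, with $t=v$ and $j=1$. This assignment falsifies only clauses of $L_{v,1}$. These contain variables of $v$, which have not been queried, so the answers do not falsify them. Hence the walk does stop after $q$ keys, at some clause $D$.

We claim that at least $q/2$ of the keys occur in $D$. Suppose not, and let $W$ be the set of vertices in $Q$ whose keys do not occur in $D$. Then $|W|>p/128$. By (\ref{eq:reach}) and Lemma~\ref{lem:guards}c., some $g\in W$ guards a vertex $t$ which is $Q$-reachable from $v$. Let the key of $g$ be $x=x_{g,j,b}$. Then $x$ occurs in every clause of $L_{t,j}$.

No clause of $L_{t,j}$ is used in the derivation of $D$. For otherwise, since $x$ does not occur in $D$, it would be resolved on along a path from that clause to $D$. It was also resolved on during the walk from $\Box$ to $D$, and this contradicts regularity.

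Extend $\sigma$ to $t$ along a path that avoids $Q$. This leaves the $\sigma$-values on $Q$ unchanged, and $t\notin Q$. So the answers extend to an assignment as in Lemma~\ref{lem:path} for the link $L_{t,j}$. This assignment satisfies every initial clause used in the derivation of $D$, but it falsifies $D$. That contradicts the soundness of resolution and proves the claim.

Finally, fix a clause $D$ of $P$. Whenever the walk queries a key that occurs in $D$, the answer falsifies the corresponding literal of $D$ with probability $1/2$, conditionally on everything before it. By the claim, the walk can stop at $D$ only if there are at least $q/2$ such queries and all their answers falsify these literals. The probability of stopping at $D$ is therefore at most $2^{-q/2}$. Since the walk always stops at some clause, $P$ has at least $2^{q/2}=2^{p/128}$ clauses.
\end{proof}

\end{document}
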